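# A Torelli theorem for isogeny classes of Prym varieties

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

This paper is about reconstructing a complex curve from abelian varieties that are given only up to isogeny. Let $C$ be a smooth projective curve of genus $g\ge 2$ over $\mathbf C$. By Torelli's theorem, $C$ is determined by its principally polarized Jacobian $J(C)$. The isogeny class of $J(C)$ is not enough: for $g=2,3$ it is shared by infinitely many curves.

Every finite étale covering $Y\to C$ supplies a further isogeny class, that of its Prym variety
$$\operatorname{Prym}(Y/C)=\operatorname{Coker}\bigl(J(C)\to J(Y)\bigr).$$
An isomorphism between the fundamental groups of two curves matches their coverings. Voloch [V, Conjecture 2.1] proposed a statement which we paraphrase as follows.

**Conjecture (Voloch).** *Let $C$ and $C'$ be complex curves of genus at least two, and let $\varphi$ be an isomorphism between their fundamental groups. If the coverings matched by $\varphi$ have isogenous Prym varieties, then $C$ and $C'$ are isomorphic.*

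Over finite fields, Booher and Voloch [BV] recover a curve, up to Frobenius twist, from the $L$-functions of its unramified characters. Their proof rests on a theorem of Zilber [Z]. A deduction of the finite field form of the conjecture along these lines is sketched in [V].

Over $\mathbf C$, the closest earlier results concern general curves. A very general Jacobian of dimension at least four is isogenous to no other Jacobian [BP]. For $g\ge7$, a general cyclic étale covering of degree at least three is determined by its polarized Prym variety [BS].

We prove the conjecture for all curves. Cyclic coverings of $p$-power degree, for a single prime $p$, are sufficient.

**Main Theorem (Theorem 2 in Section 6).** *Let $C$ and $C'$ be complex curves of genus at least two. There is a set $\mathcal P$ of primes, of positive density, with the following property. Let $p\in\mathcal P$ and let $\varphi:\pi_1(C')\to\pi_1(C)$ be an isomorphism. Suppose that the cyclic coverings of $p$-power degree matched by $\varphi$ have isogenous Prym varieties. Then there is an isomorphism $f:C'\to C$ with $f^*=\pm\varphi^*$ on $H^1(C,\mathbf Z)$.*

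The isogenies need not respect polarizations or covering transformations. It is even enough that the primitive parts of the Prym varieties have a simple factor in common (Theorem 1).

The proof reduces to curves over a number field and shows that $\varphi^*$ commutes with an open subgroup of the Galois group. The theorems of Faltings and Torelli then apply. Two difficulties have to be met.

1. We have no control over the fields of definition of the isogenies. They only tell us that certain eigenvalues of Galois elements agree up to roots of unity, for a character $\chi$ of $C$ and an unknown multiple of $\varphi^*\chi$.
2. Such coincidences carry no information unless the eigenvalues really move with $\chi$. This has to be shown for an arbitrary curve, whose Jacobian may for instance have complex multiplication.

We handle them as follows.

1. The eigenvalues vary $p$-adic analytically with $\chi$, as in the work of Ihara [I] and in the Mellin transform of Gabber and Loeser [GL]. By a theorem of Monsky [M], the pairs of characters with a coincidence form a finite union of cosets, which the Galois group permutes. Rigidity of this kind has been used for families of modular forms by Hida [H]; see also [Sb].
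2. An eigenvalue that does not move forces the Prym variety to have a factor from a fixed finite list. We choose $p$ so that all members of the list have positive $p$-rank. A theorem of Raynaud [R] shows that the Prym variety has $p$-rank zero at some place. The use of $p$-ranks of coverings to distinguish curves is familiar from anabelian geometry; see [T].

Section 2 contains the interpolation of eigenvalues, and Section 3 describes the set of coincidences. The finite list is constructed in Section 4. In Section 5 we choose $\mathcal P$ and prove the key statement, Proposition 5.3. The theorems are proved in Section 6. The Appendix gives a proof of the result of Raynaud in the form we use.

## §1. Notations

A curve is smooth, projective, geometrically connected and of genus at least two. We regard $\bar{\mathbf Q}$ as a subfield of $\mathbf C$. Homomorphisms, isogenies and simple factors of abelian varieties are taken over an algebraically closed field, and $\sim$ denotes isogeny. "Almost all" means all but finitely many.

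For a complex curve $C$ of genus $g$ and a prime $p$ we put $J=J(C)$ and
$$H=H^1(C,\mathbf Z),\qquad T=H\otimes\mathbf Z_p,\qquad V=H\otimes\mathbf Q_p,$$
$$X=V/T=\operatorname{Hom}(\pi_1(C),\mathbf Q_p/\mathbf Z_p).$$
The same objects for a second curve $C'$ carry a prime. We fix an isomorphism $e:\mathbf Q_p/\mathbf Z_p\to\mu_{p^\infty}(\bar{\mathbf Q}_p)$.

For $\chi\in X$, let $C_\chi\to C$ be the cyclic covering defined by $\operatorname{Ker}\chi$. For $\chi\ne0$ the *primitive Prym variety* is
$$P(\chi)=\operatorname{Prym}(C_\chi/C_{p\chi}).$$
It is nonzero by the Riemann–Hurwitz formula, and
$$\operatorname{Prym}(C_\chi/C)\sim\operatorname{Prym}(C_{p\chi}/C)\times P(\chi).\tag{1.1}$$

In Sections 2, 3 and 5, the curves $C$ and $C'$ are defined over a number field $k$ and have $k$-rational base points. We write $\Gamma=\operatorname{Gal}(\bar{\mathbf Q}/k)$.

## §2. Galois action on the Mellin transform

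Let $\Pi$ be the pro-$p$ completion of $\pi_1(C)$. The base point gives an action of $\Gamma$ on $\Pi$, which induces the usual action on $T$ and $X$. For $\chi\neq0$ put
$$M(\chi)=H^1\bigl(\Pi,\bar{\mathbf Q}_p(e\circ\chi)\bigr).$$
The stabilizer $\Gamma_\chi$ of $\chi$ acts on this space.

The pointed covering $C_\chi$ has a model over the fixed field of $\Gamma_\chi$. Decompose $H^1(C_\chi,\bar{\mathbf Q}_p)$ under the covering group. The characters that are not faithful give the cohomology of $C_{p\chi}$. So if $\chi$ has order $n$, we have an isomorphism of $\Gamma_\chi$-modules
$$H^1(P(\chi),\bar{\mathbf Q}_p)\simeq\bigoplus_{a\in(\mathbf Z/n\mathbf Z)^\times}M(a\chi).\tag{2.1}$$

Let $\Lambda=\mathbf Z_p[[\Pi^{ab}]]$, a power series ring in $2g$ variables. The character $e\circ\chi$ extends to a homomorphism $\Lambda\to\bar{\mathbf Q}_p$, written $f\mapsto f(\chi)$. An element vanishing at every $\chi$ is zero, since it is zero in every finite group ring. Because $\Lambda$ is a domain, vanishing at every $\chi\ne0$ is already enough.

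**Proposition 2.1.** *Suppose that $\sigma\in\Gamma$ acts trivially on $T$. There is a monic polynomial $F_\sigma(t)\in\Lambda[t]$ whose specializations are*
$$F_\sigma(\chi;t)=\det\bigl(t-\sigma\mid M(\chi)\bigr)\quad(\chi\ne0),\qquad F_\sigma(0;t)=(t-1)^{2g-2}.$$
*Moreover $F_{\gamma\sigma\gamma^{-1}}(\gamma\chi;t)=F_\sigma(\chi;t)$ for all $\gamma\in\Gamma$ and $\chi\in X$.*

*Proof.* Let $d:\Pi\to D$ be the universal continuous crossed homomorphism to a compact $\Lambda$-module. The group $\Pi$ has generators $a_i,b_i$ with the single relation $\prod[a_i,b_i]=1$. Fox calculus gives
$$D=\Lambda^{2g}/\Lambda r,\qquad r=(1-b_1,\ a_1-1,\ \dots,\ 1-b_g,\ a_g-1).$$

Since $\sigma$ is trivial on $\Pi^{ab}$, the map $d\circ\sigma^{-1}$ is again a crossed homomorphism. It therefore defines a $\Lambda$-linear endomorphism of $D$. Lift this to an endomorphism $U$ of $\Lambda^{2g}$. Then $Ur=ur$ for some $u\in\Lambda$. At $\chi=0$ the module $D$ specializes to $\Pi^{ab}$, so $U(0)=1$.

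Let $\chi\ne0$. Then $r(\chi)\ne0$, and the space of cocycles with values in $\bar{\mathbf Q}_p(e\circ\chi)$ is dual to $\bar{\mathbf Q}_p^{2g}/\langle r(\chi)\rangle$. The coboundaries form a line, on which $\sigma$ acts trivially. Hence
$$\det(t-U(\chi))=(t-u(\chi))(t-1)\det\bigl(t-\sigma\mid M(\chi)\bigr).$$

The remainder of $\det(t-U)$ on division by $(t-u)(t-1)$ thus vanishes at every $\chi\neq0$, and is zero. Let $F_\sigma$ be the quotient. Then $F_\sigma(0;t)$ is a monic divisor of $(t-1)^{2g}$ of degree $2g-2$, which gives the second formula.

The last assertion holds because $\gamma$ induces an isomorphism $M(\chi)\to M(\gamma\chi)$ carrying $\sigma$ to $\gamma\sigma\gamma^{-1}$. ∎

## §3. Coincidences of eigenvalues

### §3.1 Flats

Let $L$ be a lattice in a finite-dimensional $\mathbf Q_p$-vector space $E$. A *flat* in $E/L$ is a translate of the image of a subspace $W\subset E$. We call $W$ its *direction*. A subset of $E/L$ is *closed* if it is a finite union of flats.

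For large $m$, a flat has exactly $p^{m\dim W}$ points killed by $p^m$. The intersection of two flats is closed. It follows that a flat contained in a finite union of flats lies in one of them, and that a closed set has finitely many maximal flats. By induction on dimension, closed sets satisfy the descending chain condition. Thus any intersection of closed sets is closed. Projections of closed sets are also closed.

**Theorem (Monsky [M, Theorem 2.6]).** *For $f\in\mathbf Z_p[[x_1,\dots,x_n]]$, the set*
$$\bigl\{(y_1,\dots,y_n)\in(\mathbf Q_p/\mathbf Z_p)^n\bigm| f(e(y_1)-1,\dots,e(y_n)-1)=0\bigr\}$$
*is closed.*

### §3.2 The set $R$

Let $N$ be the kernel of the action of $\Gamma$ on $T\oplus T'$. For $\sigma\in N$, Proposition 2.1 gives polynomials $F_\sigma$ and $F'_\sigma$ for the two curves.

**Definition.** Let $R\subset X\times X'$ be the set of pairs $(\chi,\chi')$ with the following property. For every $\sigma\in N$ there are roots $\alpha$ of $F_\sigma(\chi;t)$ and $\alpha'$ of $F'_\sigma(\chi';t)$ such that $\alpha/\alpha'$ is a root of unity.

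**Proposition 3.1.**

1. *The set $R$ is closed.*
2. *It is stable under $\Gamma$ and under multiplication by $\mathbf Z_p^\times$.*
3. *If $\chi,\chi'\neq0$ and $\operatorname{Hom}(P(\chi),P'(\chi'))\ne0$, then $(\chi,a\chi')\in R$ for some $a\in\mathbf Z_p^\times$.*

*Proof.* (1) Fix $\sigma\in N$. Modulo the maximal ideal of $\bar{\mathbf Z}_p$ we have $F_\sigma(\chi;t)\equiv F_\sigma(0;t)$. So all roots $\alpha_i$ of $F_\sigma(\chi;t)$ are congruent to $1$. The same holds for the roots $\alpha'_j$ of $F'_\sigma(\chi';t)$. If $\alpha_i/\alpha_j'$ is a root of unity, its order is therefore a power of $p$.

The resultant $\prod_{i,j}(\alpha_i-z\alpha'_j)$ is an integral polynomial in $z$ and the coefficients of $F_\sigma(\chi;t)$ and $F'_\sigma(\chi';t)$. Put $z=e(y)$. By Monsky's theorem, the zero set of the resultant in $X\times X'\times\mathbf Q_p/\mathbf Z_p$ is closed. Project it to $X\times X'$ and intersect over all $\sigma\in N$. The result is $R$.

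(2) Stability under $\Gamma$ follows from the last assertion of Proposition 2.1, since $N$ is normal. For $b\in\mathbf Z_p^\times$, take an automorphism of $\bar{\mathbf Q}_p$ over $\mathbf Q_p$ that raises $p$-power roots of unity to the $b$-th power. It carries $F_\sigma(\chi;t)$ to $F_\sigma(b\chi;t)$, and likewise for $F'_\sigma$.

(3) A nonzero homomorphism induces a nonzero map on $H^1$, which commutes with an open subgroup $\Gamma_1\subset\Gamma_\chi\cap\Gamma_{\chi'}$. By (2.1) there are units $b,b'$ and a nonzero $\Gamma_1$-map $M'(b'\chi')\to M(b\chi)$.

For any $\sigma\in N$, some positive power of $\sigma$ lies in $\Gamma_1$. This power has a common eigenvalue on the two spaces. Hence $(b\chi,b'\chi')\in R$, and by (2) we may take $a=b'/b$. ∎

## §4. Abelian varieties dependent on a given one

Let $B$ be an abelian variety over a number field and let $\ell$ be a prime. Let $G_\ell(B)$ be the identity component of the Zariski closure of the Galois image in $\operatorname{GL}(H^1(B,\mathbf Q_\ell))$. It does not change under finite extension of the ground field. For a place $v$ of good reduction, let $\Phi_v(B)\subset\bar{\mathbf Q}^\times$ be the group generated by the Frobenius eigenvalues.

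We use four known results.

- **Faltings [F].** The group $G_\ell(B)$ is reductive, and its commutant in $\operatorname{End}H^1(B,\mathbf Q_\ell)$ is spanned by the endomorphisms of $B$. Applied to a product, this also describes equivariant maps between two abelian varieties.
- **Bogomolov [B].** The Galois image contains an open subgroup of $G_\ell(B)(\mathbf Q_\ell)$.
- **Serre [Se].** For $v\nmid\ell$, the rank of $\Phi_v(B)$ is at most the rank of $G_\ell(B)$, with equality for infinitely many $v$. In particular, the rank of $G_\ell(B)$ is independent of $\ell$. We denote it by $\operatorname{rk}B$.
- **Pink [P, Theorem 5.10, Corollary 5.11].** Over $\bar{\mathbf Q}_\ell$, the group $G_\ell(B)$ is generated by cocharacters whose weights on $H^1(B)$ lie in $\{0,1\}$. The irreducible constituents of $H^1(B)$ are minuscule, so the weights of each constituent form one orbit of the Weyl group.

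**Definition.** Let $A$ be an abelian variety over $\bar{\mathbf Q}$. A simple abelian variety $B$ over $\bar{\mathbf Q}$ is *dependent on $A$* if $\operatorname{rk}(A\times B)=\operatorname{rk}A$.

**Proposition 4.1.** *Up to isogeny, only finitely many simple abelian varieties are dependent on $A$.*

*Proof.* Fix $\ell$. Let $\mathfrak g$ be the Lie algebra of $G_\ell(A)$ over $\bar{\mathbf Q}_\ell$, and let $\mathfrak t$ be the Lie algebra of a maximal torus. Let $\Sigma\subset\mathfrak t$ be the finite set of elements whose eigenvalues on $H^1(A)$ lie in $\{0,1\}$.

Let $B$ be dependent on $A$. The surjection $G_\ell(A\times B)\to G_\ell(A)$ is a map between reductive groups of equal rank, so its kernel is finite. Thus $\mathfrak g$ is also the Lie algebra for $A\times B$, and it acts on $H^1(B)$.

Let $\Sigma_B\subset\Sigma$ consist of the elements whose eigenvalues on $H^1(B)$ also lie in $\{0,1\}$. By Pink's theorem, the span of $\Sigma_B$ maps onto $\mathfrak g/[\mathfrak g,\mathfrak g]$ and has nonzero projection to every simple factor. This span is stable under the Weyl group, so it contains the Cartan subalgebra of every simple factor. Therefore $\Sigma_B$ spans $\mathfrak t$.

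A weight of $H^1(B)$ is consequently a linear form taking values in $\{0,1\}$ on some spanning subset of $\Sigma$. There are finitely many such forms. So only finitely many irreducible representations of $\mathfrak g$ can occur in $H^1(B)$ as $B$ varies.

Suppose that $B_1$ and $B_2$ are dependent on $A$ and have an irreducible constituent in common. The Lie algebra for $A\times B_1\times B_2$ is again $\mathfrak g$. Faltings' theorem gives $\operatorname{Hom}(B_1,B_2)\ne0$, and hence $B_1\sim B_2$. ∎

**Proposition 4.2.** *Let $A$ and $P$ be abelian varieties over a number field $k_1$, and let $p$ be a prime. Suppose that every $\sigma\in\operatorname{Gal}(\bar{\mathbf Q}/k_1)$ acting trivially on $H^1(A,\mathbf Q_p)$ has a root of unity among its eigenvalues on $H^1(P,\mathbf Q_p)$. Then $P$ has a simple factor dependent on $A$.*

*Proof.* Put $G=G_p(A\times P)$. Let $K$ be the identity component of the kernel of $G\to G_p(A)$.

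By Bogomolov's theorem, every element of $K(\mathbf Q_p)$ close enough to $1$ is the image of some $\sigma$ as in the statement. Its eigenvalues are close to $1$, so the one that is a root of unity equals $1$. These elements are Zariski dense in $K$. Hence every element of $K$ has the eigenvalue $1$ on $H^1(P)$.

Extend scalars to $\bar{\mathbf Q}_p$. Let $S$ be a maximal torus of $G$, and let $S_K$ be the identity component of $S\cap K$. A torus is not a finite union of proper closed subgroups. So some weight of $S$ on $H^1(P)$ is trivial on $S_K$. It occurs in an irreducible constituent $W$ of $H^1(B)$, for some simple factor $B$ of $P$.

Since $K$ is normal, the Weyl group preserves $S_K$. By Pink's theorem, all weights of $W$ are therefore trivial on $S_K$. Equivalently, each weight of $W$ has a nonzero multiple in the group generated by the weights of $H^1(A)$.

Enlarge $k_1$ so that the Galois image lies in $G$, and so that $B$ and its endomorphisms are defined over $k_1$. Let $v\nmid p$ be a place of good reduction. The semisimple part of Frobenius is conjugate to an element of $S$. Thus each of its eigenvalues on $W$ has a positive power in $\Phi_v(A)$.

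Let $E$ be the center of $\operatorname{End}(B)\otimes\mathbf Q$. The embeddings $\tau$ of $E$ give a decomposition
$$H^1(B,\bar{\mathbf Q}_p)=\bigoplus_\tau H_\tau .$$
By Faltings' theorem this is the isotypic decomposition. So one summand $H_{\tau_0}$ is a sum of copies of $W$.

The characteristic polynomial of Frobenius on $H_\tau$ is $\tau(Q)$ for a single polynomial $Q\in E[t]$; see [Ri, Chapter II]. Hence every Frobenius eigenvalue of $B$ is conjugate over $\mathbf Q$ to an eigenvalue on $W$. The group $\Phi_v(A)$ is stable under conjugation. It follows that every Frobenius eigenvalue of $B$ has a positive power in $\Phi_v(A)$.

We have shown that $\Phi_v(A\times B)$ and $\Phi_v(A)$ have the same rank for almost all $v$. Serre's theorem gives $\operatorname{rk}(A\times B)=\operatorname{rk}A$. ∎

## §5. The $p$-rank and the choice of $p$

### §5.1 Coverings that do not extend to the reduction

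Let $w$ be a place of $\bar{\mathbf Q}$ above $p$. The semistable reduction at $w$ of an abelian variety $B$ is an extension of an abelian variety by a torus. Let $f_w(B)$ be the $p$-rank of the abelian part plus the dimension of the torus. This number is invariant under isogeny and additive in products.

If $C$ has good reduction $C_w$, specialization gives a subgroup
$$U_w=H^1(C_w,\mathbf Q_p/\mathbf Z_p)\subset X.$$
It consists of the characters whose coverings extend to étale coverings of the smooth model. The inertia group at $w$ acts trivially on $U_w$, and $\gamma U_w=U_{\gamma w}$ for $\gamma\in\Gamma$.

**Proposition 5.1 (Raynaud).** *If $C$ has good reduction at $w$ and $\chi\notin U_w$, then $f_w(P(\chi))=0$.*

A proof is given in the Appendix.

### §5.2 The set $\mathcal P$

Put $A=J\times J'$. By Proposition 4.1, there are finitely many isogeny classes of simple abelian varieties dependent on $A$. Choose representatives $B_1,\dots,B_s$. This list does not depend on a prime.

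Choose a prime $\ell>2\max\dim B_i$. Enlarge $k$ so that $A$ has semistable reduction everywhere, the $B_i$ are defined over $k$, and their $\ell$-torsion points are $k$-rational.

**Lemma 5.2.** *Every sufficiently large prime $p$ that splits completely in $k$ has the following properties.*

1. *The curves $C,C'$ and the $B_i$ have good reduction at every place $w\mid p$, and $f_w(B_i)>0$.*
2. *No nonzero $\Gamma$-submodule of $X[p]$ or $X'[p]$ is unramified at all places above $p$.*

*Proof.* (1) Good reduction holds for large $p$. Let $v\mid p$ be a place of $k$, so that its residue field is $\mathbf F_p$. Put $d=\dim B_i$, and let $a_v$ be the trace of Frobenius on $B_i$.

We have $a_v\equiv2d\not\equiv0\pmod\ell$. For $p>4d^2$ this gives
$$0<|a_v|\le2d\sqrt p<p.$$
So $p\nmid a_v$, and some Frobenius eigenvalue is a $p$-adic unit. This means that $f_w(B_i)>0$.

(2) Let $h$ be the narrow class number of $k$, and fix a place $v_0$ of good reduction. Suppose that $v_0\nmid p$ and that there is such a submodule, of dimension $d\geq1$.

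Inertia groups away from $p$ act unipotently. The determinant of the submodule is therefore unramified at every finite place, and its $h$-th power is trivial.

Evaluate it at Frobenius at $v_0$. We find a product $\beta$ of $d$ Frobenius eigenvalues of $A$ such that $p$ divides the norm of $\beta^h-1$. Since $|\beta|>1$, this norm is nonzero. There are finitely many possible $\beta$, so $p$ is bounded. ∎

**Definition.** Let $\mathcal P$ be the set of primes that split completely in $k$ and satisfy (1) and (2). It has positive density.

**Proposition 5.3.** *Let $p\in\mathcal P$ and $(\chi,\chi')\in R$. Then $\chi=0$ if and only if $\chi'=0$.*

*Proof.* By symmetry it is enough to exclude $(\chi,0)\in R$ with $\chi\ne0$.

All roots of $F'_\sigma(0;t)$ equal $1$. So every $\sigma\in N$ has a root of unity among its eigenvalues on $M(\chi)$. By (2.1) and Proposition 4.2, some $B_i$ is a factor of $P(\chi)$. Lemma 5.2 (1) then gives $f_w(P(\chi))>0$ for every $w\mid p$.

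By Proposition 5.1, the character $\chi$ lies in $\bigcap_{w\mid p}U_w$. This intersection is stable under $\Gamma$ and unramified at all places above $p$. Its $p$-torsion subgroup is nonzero, contrary to Lemma 5.2 (2). ∎

**Corollary.** *Let $p\in\mathcal P$, and let $Z$ be a maximal flat of $R$ that projects onto $X$. Then the direction of $Z$ is the graph of an injective linear map $\psi:V\to V'$ commuting with an open subgroup of $\Gamma$.*

*Proof.* The flat $Z$ contains a point above $0\in X$. By Proposition 5.3 this point is $(0,0)$. Hence $Z$ is the image of its direction $W$.

The same proposition gives $W\cap V=W\cap V'=0$. Since $W$ projects onto $V$, it is the graph of an injective map.

Finally, $\Gamma$ permutes the finitely many maximal flats of $R$. So the stabilizer of $W$ is a closed subgroup of finite index. ∎

## §6. Main Theorem

**Theorem 1.** *Let $C$ and $C'$ be complex curves. There is a set $\mathcal P$ of primes, of positive density, such that the following hold for every $p\in\mathcal P$.*

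1. *Let $\phi:H\to H'$ be an injective homomorphism. If*
$$\operatorname{Hom}(P(\chi),P'(\phi\chi))\ne0$$
*for almost all $\chi\in X$, then $\phi$ is a morphism of Hodge structures.*
2. *Suppose that for almost all $\chi\in X$ there is a nonzero $\chi'\in X'$ with $\operatorname{Hom}(P(\chi),P'(\chi'))\neq0$. Then $J$ is isogenous to an abelian subvariety of $J'$.*

*Proof.*

**The case of curves over $\bar{\mathbf Q}$.** Take $k$ and $\mathcal P$ as in Section 5.

(1) Let $W_1,\dots,W_n\subset V\oplus V'$ be the directions of the maximal flats of $R$. Take a nonzero $x\in T$. By Proposition 3.1 (3), for every large $m$ there is $a_m\in\mathbf Z_p^\times$ with
$$p^{-m}(x,\,a_m\phi x)\in R\pmod{T\oplus T'}.$$

Pass to a subsequence for which these points lie in one maximal flat, with direction $W_i$, and for which $a_m$ converges to a unit $a$. This flat is a translate of the image of $W_i$ by a point of some order $p^c$. Therefore
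$$(x,a_m\phi x)\in W_i+p^{m-c}(T\oplus T').$$
Letting $m\to\infty$, we obtain $(x,a\phi x)\in W_i$.

If $W_i$ does not project onto $V$, then $x$ lies in its projection, which is a proper subspace. Otherwise $W_i$ is the graph of a map $\psi_i$ as in the Corollary, and $x\in\operatorname{Ker}(\psi_i-a\phi)$.

Since $\phi$ is injective, this kernel is nonzero for only finitely many $a$. Indeed, if $\lambda$ is a left inverse of $\phi$, such an $a$ is an eigenvalue of $\lambda\psi_i$.

Thus $V$ is the union of finitely many subspaces of these two kinds. One of them equals $V$, so $\psi_i=a\phi$ for some $i$ and some unit $a$. Hence $\phi$ commutes with an open subgroup of $\Gamma$.

By Faltings' theorem, $\phi$ lies in
$$\operatorname{Hom}(J',J)\otimes\mathbf Q_p\subset\operatorname{Hom}(H,H')\otimes\mathbf Q_p.$$
Being rational, it lies in $\operatorname{Hom}(J',J)\otimes\mathbf Q$. So it is a morphism of Hodge structures.

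(2) By Proposition 3.1 (3), the projection of $R$ contains almost all of $X$. Hence some maximal flat projects onto $X$. The Corollary gives an embedding $V\to V'$ commuting with an open subgroup of $\Gamma$, and the assertion follows from Faltings' theorem.

**The general case.** Choose a smooth connected variety $S$ over $\bar{\mathbf Q}$, two families of pointed curves over $S$, and a point $s_0\in S(\mathbf C)$ above the generic point, such that the fibres at $s_0$ are $C$ and $C'$.

By the specialization theorem of Serre and Noot [N, §1], there is a point $s\in S(\bar{\mathbf Q})$ for which $\operatorname{End}(J_s\times J'_s)$ and $\operatorname{End}(J\times J')$ have the same rank. Take for $\mathcal P$ the set attached to $(C_s,C'_s)$. Choose a path from $s_0$ to $s$, and use it to identify cohomology groups and characters.

Every covering $C_\chi$ or $C'_{\chi'}$ extends to a family over a finite étale covering of $S$. Since $s_0$ lies above the generic point, a homomorphism between the fibres at $s_0$ of two abelian schemes extends over a further finite étale covering. Consequently the hypotheses of (1) and (2) pass to $(C_s,C'_s)$.

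For the same reason, parallel transport gives an injection
$$\operatorname{End}(J\times J')\otimes\mathbf Q\longrightarrow\operatorname{End}(J_s\times J'_s)\otimes\mathbf Q.$$
It is bijective by the choice of $s$. The conclusions therefore pass back from $s$ to $s_0$. ∎

**Theorem 2.** *Let $C,C'$ and $\mathcal P$ be as in Theorem 1. Let $p\in\mathcal P$, and let $\varphi:\pi_1(C')\to\pi_1(C)$ be an isomorphism. Suppose that*
$$\operatorname{Prym}(C_\chi/C)\sim\operatorname{Prym}(C'_{\varphi^*\chi}/C')\qquad\text{for all }\chi\in X.$$
*Then there is an isomorphism $f:C'\to C$ with $f^*=\pm\varphi^*$ on $H$. In particular, Voloch's conjecture holds.*

*Proof.* By (1.1) and Poincaré's complete reducibility, $P(\chi)\sim P'(\varphi^*\chi)$ for all $\chi\ne0$. Theorem 1 (1) shows that $\varphi^*:H\to H'$ is an isomorphism of integral Hodge structures.

Both curves are aspherical, so $\varphi$ induces an isomorphism of their cohomology rings. Hence $\varphi^*$ preserves the intersection forms up to sign. The negative of a polarization is not a polarization, so the sign is positive.

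Thus $\varphi^*$ comes from an isomorphism of principally polarized Jacobians. By Torelli's theorem, it is induced up to sign by an isomorphism of curves. ∎

**Remark.** The variant in which the matching of Prym varieties is not required to come from $\varphi$ is also mentioned in [V]. In that situation Theorem 1 (2) recovers the isogeny class of the Jacobian. We do not prove that it recovers the curve.

## §Appendix. The proof of Proposition 5.1

The argument is that of Raynaud [R]. We work over a complete discrete valuation ring with residue field $\bar{\mathbf F}_p$. We enlarge it whenever necessary, so that the coverings under discussion, their automorphisms and their stable models are defined.

Let $\mathcal C$ be the smooth model of $C$. Let $\nu$ be the valuation of its function field given by the generic point of $C_w$.

**Lemma A.1.** *Let $Z\to C$ be a geometrically connected étale Galois covering whose group $Q$ is a $p$-group. Then $\nu$ has exactly one extension to the function field of $Z$. If the inertia group of this extension is trivial, then $Z$ extends to a finite étale covering of $\mathcal C$.*

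*Proof.* The second assertion is purity of the branch locus.

For the first, suppose that a decomposition group is a proper subgroup of $Q$. It is then contained in a normal subgroup of index $p$. The valuation $\nu$ splits completely in the corresponding covering of degree $p$.

By purity, this covering extends to a connected finite étale covering of $\mathcal C$. Its special fibre is connected and smooth, hence irreducible. So $\nu$ has only one extension to it, which is a contradiction. ∎

Let $Y=C_\chi$ for some $\chi\in X$. Let $\mathcal Y$ be its stable model, with special fibre $Y_w$. The covering extends to a morphism $\mathcal Y\to\mathcal C$, since $C_w$ contains no rational curve. By Lemma A.1, exactly one component of $Y_w$ dominates $C_w$. Denote its normalization by $Y_0$.

**Lemma A.2.** *We have $f_w(J(Y))=\dim H^1(Y_0,\mathbf F_p)$.*

*Proof.* The semistable reduction of $J(Y)$ is $\operatorname{Pic}^0(Y_w)$, so
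$$f_w(J(Y))=\dim H^1(Y_w,\mathbf F_p).$$
The restriction map $H^1(Y_w,\mathbf F_p)\to H^1(Y_0,\mathbf F_p)$ is surjective. Let $I$ be its kernel. It is stable under the covering group of $Y\to C$.

The subspace $I$ defines a connected étale covering of $Y_w$ of degree $|I|$. This lifts to an étale covering of $\mathcal Y$, whose generic fibre $Z$ is geometrically connected. Because $I$ is stable, $Z\to C$ is Galois, and its group is a $p$-group.

The covering is trivial over $Y_0$, so $\nu$ has $|I|$ extensions to $Z$. Lemma A.1 gives $I=0$. ∎

*Proof of Proposition 5.1.* Let $\chi\notin U_w$, and put $Y=C_\chi$ and $Y^-=C_{p\chi}$.

By Lemma A.1, the inertia group of $\nu$ in $Y\to C$ is nontrivial. The covering group is cyclic, so this inertia group contains its subgroup of order $p$. That subgroup is the covering group of $Y\to Y^-$.

Hence $Y_0\to Y_0^-$ is purely inseparable, and it induces an isomorphism on étale cohomology. Lemma A.2 gives
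$$f_w(P(\chi))=f_w(J(Y))-f_w(J(Y^-))=0.\qquad∎$$
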